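\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage{esint}
\usepackage[toc,page]{appendix}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\SBV}{\mathrm{SBV}}
\newcommand{\GSBV}{\mathrm{GSBV}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dm}{\,\mathrm{d}}

\title{Higher integrability of the gradient for free discontinuity problems with measurable coefficients}
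\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider free discontinuity functionals with $p$-growth whose bulk and surface densities are merely Borel. We show that the gradient of a local minimizer is locally integrable to a power larger than $p$, in every dimension and for vector-valued maps. This extends the theorem of Meyers and Giaquinta--Giusti to problems with cracks. As a consequence, the bulk energy is negligible at the surface scale outside a set of dimension smaller than $n-1$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be an open subset of $\R^n$, with $n \geq 2$, and let $m \geq 1$ and $1 < p < \infty$. We study the local minimizers of
\begin{equation}\label{eq_F}
\FF(u) := \int_X f(x,u,\nabla u) \dm\LL^n + \int_{J_u} g(x,\nu_u) \dm\HH^{n-1}
\end{equation}
among generalized special functions of bounded variation $u \colon X \to \R^m$. Here $J_u$ is the jump set of $u$ and $\nu_u$ is its normal (see Appendix~\ref{app_bv}). The densities are Borel functions, $g$ is even in its second variable, and we only assume that for some $L \geq 1$,
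\begin{equation}\label{eq_growth}
L^{-1}|\xi|^p - L \leq f(x,z,\xi) \leq L(1 + |\xi|^p), \qquad L^{-1} \leq g(x,\nu) \leq L.
\end{equation}
The model case is the Mumford--Shah functional. The class also contains static energies of brittle fracture in nonlinear elasticity (\cite{DFT}) and energies of brittle composites (\cite{BDV}).

When there is no surface term, the growth condition alone implies that the gradient of a minimizer lies in $L^q_{\loc}$ for some $q > p$. This is due to Meyers (\cite{Meyers}) for linear equations and to Giaquinta--Giusti (\cite{GG}) for general integrals. De Giorgi conjectured a gain of integrability for the Mumford--Shah functional. It was obtained by De Lellis--Focardi (\cite{DLF}) for $n=2$ and by De Philippis--Figalli (\cite{DPF}) for all $n$. Labourie--Milakis (\cite{LM}) recast the argument of \cite{DPF} as an abstract lemma and applied it to the thermal insulation problem, and Labourie--Lemenant (\cite{LL}) treated connected cracks in planar linear elasticity. The recent preprints \cite{Deangelis}, \cite{OpenAI} on the Mumford--Shah conjecture give a complete local description of the planar model case.

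These works deal with quadratic bulk energies with constant coefficients, and they use the smoothness of the jump set near its flat points. No $\varepsilon$-regularity theorem is available under (\ref{eq_growth}). Even the density and uniform rectifiability estimates for quasiminimizers (\cite{David}, \cite{BL}, \cite{Labourie}) are proved for bulk energies with constant coefficients. To our knowledge, it was open whether the theorem of Meyers and Giaquinta--Giusti holds for (\ref{eq_F}), even for the planar scalar functional $\int \langle A(x)\nabla u, \nabla u\rangle + \HH^1(J_u)$ with a measurable elliptic matrix $A$.

We answer this question in full. There exists $\alpha > 0$, depending only on $n$, $m$, $p$, $L$, such that every local minimizer of (\ref{eq_F}) satisfies $|\nabla u|^p \in L^{1+\alpha}_{\loc}(X)$, with a scale invariant estimate (Theorem~\ref{thm_integrability}). The result holds for a class of quasiminimizers. For the natural boundary condition, it extends up to the boundary of a Lipschitz domain (Corollary~\ref{cor_boundary}).

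The plan of the proof comes from \cite{DPF}, in the form given in \cite[Lemma 4.2]{LM}: the energy of a ball is at most $Cr^{n-1}$, there is an elliptic estimate in flat balls, and the non-flat part is porous, so its contribution decays geometrically through the scales. Two things have to change. First, we replace $\varepsilon$-regularity by a reverse H\"older inequality in flat balls (Theorem~\ref{thm_reverse}), which requires no regularity of $J_u$. Second, a flat ball may now contain many small non-flat balls, so a hole can no longer be discarded once it has been found. We iterate inside the holes as well, and we give a ball $B$ of radius $r$ the weight
\begin{equation*}
\Big(r^{n-1} \int_B |\nabla u|^p \dm\LL^n\Big)^{1/2}.
\end{equation*}
Outside the holes, porosity makes the sum of the first factors small. Inside the holes, Gehring's argument (\cite{Gehring}) makes the sum of the second factors small. In both cases the total weight decreases.

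Following the observation of Ambrosio--Fusco--Hutchinson (\cite{AFH}), we then bound the dimension of the singular part (Theorem~\ref{thm_dimension}). Our exponent comes from a compactness argument and we do not address its optimal value. We also do not treat surface densities that depend on the traces of $u$, such as the one in \cite{LM}.

\section{Generalities about quasiminimizers}

\subsection{Definition}

\textbf{Notations}. Balls are open, $B_r$ stands for $B(0,r)$, and $tB$ is the ball concentric with $B$ and $t$ times as large. A ball is \emph{admissible} if it is contained in $X$ and its radius is at most $1$. We write $|E|$ for $\LL^n(E)$, and we often omit $\dm\LL^n$ in integrals. Inclusions between jump sets and reduced boundaries hold up to $\HH^{n-1}$-null sets. We fix $Q \geq 1$. Unless stated otherwise, constants depend only on $n$, $m$, $p$, $Q$.

\begin{defi}\label{defi_quasi}
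Let $0 \leq a \leq 1$. A function $u \in \GSBV^p_{\loc}(X)$ is a \emph{quasiminimizer} (with parameter $a$) if for all balls $B \subset\subset X$ and all $v \in \GSBV^p_{\loc}(X)$ such that $v = u$ a.e.\ outside $B$,
\begin{equation}\label{eq_quasi}
\int_B |\nabla u|^p + \HH^{n-1}(J_u \setminus J_v) \leq Q\Big(\int_B |\nabla v|^p + \HH^{n-1}(J_v \setminus J_u) + a|B|\Big).
\end{equation}
\end{defi}

The set differences are taken from David's definition \cite[Definition 7.21]{David}. A \emph{local minimizer} of (\ref{eq_F}) is a function $u \in \GSBV^p_{\loc}(X)$ whose energy in $\overline{B}$ does not exceed that of $v$, for all $B$ and $v$ as above. Since $\nu_u = \pm\nu_v$ at $\HH^{n-1}$-a.e.\ point of $J_u \cap J_v$, the surface energies cancel on this set. Thus a local minimizer is a quasiminimizer with $Q = 2L^2$ and $a = 1$.

To a quasiminimizer we associate the function $w := (|\nabla u|^p + a)^{1/p}$ and the measures
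\begin{equation}
\mu(E) := \int_E w^p, \qquad \sigma(E) := \mu(E) + \HH^{n-1}(J_u \cap E).
\end{equation}
For an admissible ball $B(x,r)$, the normalized bulk energy and the flatness are
\begin{subequations}
\begin{align}
\omega(x,r) &:= r^{1-n}\mu(B(x,r)),\\
\beta(x,r) &:= \inf_V \ r^{-n}\int_{B(x,r)} \dist(y,V) \dm\sigma(y),\label{eq_beta}
\end{align}
\end{subequations}
where $V$ ranges over all affine hyperplanes. We will use the obvious inequalities
\begin{align}
\beta(x,r) &\leq r^{1-n}\sigma(B(x,r)),\label{eq_beta_mass}\\
\beta(y,s) &\leq (r/s)^n \beta(x,r) \quad \text{if } B(y,s) \subset B(x,r).\label{eq_beta_sub}
\end{align}
If $B(x,r)$ is admissible, then $y \mapsto r^{\frac{1}{p}-1}u(x+ry)$ is a quasiminimizer in $B_1$ with parameter $ar \leq 1$. This \emph{rescaling} preserves $Q$, $\omega$ and $\beta$.

\subsection{Properties}

\begin{prop}[Upper bound]\label{prop_upper}
Let $u$ be a quasiminimizer. For all admissible balls, $\sigma(B(x,r)) \leq Cr^{n-1}$.
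\end{prop}

\begin{proof}
Use (\ref{eq_quasi}) with $v = 0$ in $B(x,s)$, and let $s$ increase to $r$.
\end{proof}

The next statement concerns quasiminimizers which stay close to one or two values. Its proof is in Appendix~\ref{app_two}.

\begin{prop}[Two values]\label{prop_two}
For all $0 < b \leq 1$, there exist $C(b) \geq 1$ and $\gamma(b) > 0$ with the following property. Let $u$ be a quasiminimizer in $B_1$. Let $c_1, c_2 \in \R^m$ satisfy either $c_1 = c_2$ or $|c_1 - c_2| \geq 5b$, and set
\begin{equation}\label{eq_d}
d := \min\{|u - c_1|, |u - c_2|, b\}.
\end{equation}
\begin{enumerate}[label=(\roman*)]
\item If $c_1 = c_2$, then $\sigma(B_{1/2}) \leq C(b)\int_{B_1}(d^p + a)$.
\item If $t \geq 0$ and $|B_1 \cap \{d > t\}| \leq \gamma(b)$, then $\mu(B_{1/2}) \leq C(b)\big(t + \int_{B_1} w\big)^p$.
\end{enumerate}
\end{prop}

We deduce our substitute for the $\varepsilon$-regularity theorem.

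\begin{thm}[Reverse H\"older inequality]\label{thm_reverse}
There exist $0 < \eta_0 \leq 1$ and $C \geq 1$ such that for all quasiminimizers $u$ and all admissible balls $B = B(x,r)$ with $\beta(x,r) \leq \eta_0$,
\begin{equation}
\fint_{\frac{1}{4}B} w^p \leq C\Big(\fint_B w\Big)^p.
\end{equation}
\end{thm}

\begin{proof}
We rescale to $B = B_1$ and set $I := \int_{B_1} w$, which we may assume positive. The goal is $\mu(B_{1/4}) \leq CI^p$.

We first show that for some $\varepsilon_0 > 0$,
\begin{equation}\label{eq_light}
\HH^{n-1}(J_u \cap B_1) \leq \varepsilon_0 \quad \Longrightarrow \quad \mu(B_{1/2}) \leq CI^p.
\end{equation}
Lemma~\ref{lem_median} provides $c \in \R^m$ such that $|B_1 \cap \{|u-c| > t\}| \leq C(I/t + \varepsilon_0)$ for all $t > 0$. This is at most $\gamma(1)$ if $\varepsilon_0$ is small and $t$ is a large multiple of $I$. Then (\ref{eq_light}) follows from Proposition~\ref{prop_two}~(ii) with $b = 1$ and $c_1 = c_2 = c$.

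We turn to the general case. Let $0 < b \leq 1$ be a constant to be fixed below. Choose a hyperplane $V$ such that $\int_{B_1}\dist(\cdot,V)\dm\sigma \leq 2\eta_0$. The set $B_1 \cap \{\dist(\cdot,V) > \sqrt{\eta_0}\}$ is the union of at most two convex open sets, and its $\sigma$-measure is at most $2\sqrt{\eta_0}$. The rest of $B_1$ has volume at most $C\sqrt{\eta_0}$. Applying Lemma~\ref{lem_median} in each convex set, we find $c_1, c_2$ such that for all $t > 0$,
\begin{equation}\label{eq_two_close}
\big|B_1 \cap \{\min(|u-c_1|,|u-c_2|) > t\}\big| \leq C(I/t + \sqrt{\eta_0}).
\end{equation}
We take $t := KI$, and we choose $K \geq 1$ large and $\eta_0$ small (depending on $b$) so that the right-hand side is at most $\min\{\gamma(b), b^p\}$.

If $t \geq b$, then $I \geq b/K$ and Proposition~\ref{prop_upper} gives the result. If $|c_1 - c_2| \geq 5b$, the result is Proposition~\ref{prop_two}~(ii). In the remaining case, $|u - c_1| \leq 6b$ outside a set of measure at most $b^p$, and $a \leq CI^p \leq Cb^p$. We use Proposition~\ref{prop_two}~(i) with the single value $c_1$ and with $1$ in place of $b$. It gives $\sigma(B_{1/2}) \leq Cb^p$, where $C$ does not depend on $b$. We fix $b$ so that $Cb^p \leq 2^{1-n}\varepsilon_0$, and we conclude by (\ref{eq_light}) applied to the rescaling of $u$ in $B_{1/2}$.
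\end{proof}

\section{Porosity of the non-flat part}

We show that, at a scale which is not too small, the flat balls carry almost all the energy. For Mumford--Shah minimizers and for thermal insulation, flat balls are found by uniform rectifiability (\cite{Rigot}, \cite[Proposition 3.1]{LM}). We have no lower density bound, so we argue by compactness. Subtracting piecewise constant functions to gain compactness is a known device, see \cite{Friedrich}.

\begin{prop}[Porosity]\label{prop_porosity}
For all $\varepsilon > 0$, there exists $s_0(\varepsilon) > 0$ with the following property. For all quasiminimizers $u$ and all admissible balls $B = B(x,r)$, there exists $s \in [s_0(\varepsilon), \frac{1}{8}]$ such that
\begin{equation}\label{eq_porosity}
\sigma\big(\{y \in \tfrac{3}{4}B \mid \beta(y,sr) > \varepsilon\}\big) \leq \varepsilon^2 r^{n-1}.
\end{equation}
\end{prop}

\begin{proof}
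By rescaling, it suffices to consider $B = B_1$. Suppose that for some $\varepsilon > 0$ there are quasiminimizers $u_k$ in $B_1$ for which (\ref{eq_porosity}) fails for all $s \in [\frac{1}{k},\frac{1}{8}]$. Let $\sigma_k$, $\beta_k$ be their measures and flatness. We extract subsequences without relabeling. By Proposition~\ref{prop_upper}, $\sigma_k$ converges weakly in $B_1$ to a finite measure $\sigma_\infty$, and $\sigma_\infty(B(x,r)) \leq Cr^{n-1}$ whenever $B(x,r) \subset B_1$. In particular, $\sigma_\infty$ vanishes on $\HH^{n-1}$-null sets. Let $\beta_\infty$ be defined by (\ref{eq_beta}) with $\sigma_\infty$. We claim that
\begin{equation}\label{eq_claim}
\lim_{r \to 0}\beta_\infty(x,r) = 0 \quad \text{for $\HH^{n-1}$-a.e.\ } x \in B_1.
\end{equation}

We start by building a limit function. By the coarea formula (\ref{eq_coarea}), for each $k$ there exists $\theta \in [0,1]^m$ such that the sets $\{u_k^i > \theta_i + l\}$, where $1 \leq i \leq m$ and $l \in \Z$, have finite perimeter in $B_1$ and
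\begin{equation*}
\sum_{i,l}\HH^{n-1}\big(B_1 \cap \partial^*\{u_k^i > \theta_i + l\} \setminus J_{u_k}\big) \leq C\int_{B_1}|\nabla u_k| \leq C.
\end{equation*}
The sets $\{u_k \in z + (0,1]^m\}$, $z \in \theta + \Z^m$, form a partition of $B_1$. We list those of positive measure in order of decreasing measure as $(P_k^j)_j$, adding empty sets if needed, and we call $z_k^j$ the corresponding points $z$. A point belongs to at most two of the reduced boundaries $\partial^* P_k^j$, so $\sum_j \HH^{n-1}(B_1 \cap \partial^* P_k^j) \leq C$. We define
\begin{equation*}
v_k := \sum_j (u_k - z_k^j)\mathbf{1}_{P_k^j}.
\end{equation*}
This series of $\SBV$ functions converges absolutely in $\BV(B_1)$. Hence $v_k \in \SBV(B_1)$, and we have $|v_k| \leq \sqrt{m}$, $\nabla v_k = \nabla u_k$ and $\HH^{n-1}(J_{v_k}) \leq C$. By the compactness theorems recalled in Appendix~\ref{app_bv}, $P_k^j \to P^j$ in measure for each $j$, where $(P^j)$ is a Caccioppoli partition of $B_1$. Moreover $v_k \to v$ in $L^1$, where $v \in \SBV(B_1)$, $\nabla v \in L^p$ and $\HH^{n-1}(J_v) < \infty$. The set $S := J_v \cup \bigcup_j \partial^* P^j$ is countably $\HH^{n-1}$-rectifiable.

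We prove (\ref{eq_claim}) outside $S$. For $\HH^{n-1}$-a.e.\ $x \in B_1 \setminus S$, some $P^j$ has density $1$ at $x$ and
\begin{equation*}
\int_{B(x,r)}|\nabla v|^p + \HH^{n-1}(J_v \cap B(x,r)) = o(r^{n-1}).
\end{equation*}
At such a point, Lemma~\ref{lem_median} applied to the rescalings of $v$ gives constants $c_r$ such that
\begin{equation*}
\lim_{r \to 0}\fint_{B(x,r)}\min\{r^{\frac{1}{p}-1}|v - c_r|, 1\}^p = 0.
\end{equation*}
We apply Proposition~\ref{prop_two}~(i), with $b = 1$, to the rescaling of $u_k$ in $B(x,r)$ and to the value $r^{\frac{1}{p}-1}(z_k^j + c_r)$. Since $u_k - z_k^j = v_k$ on $P_k^j$, we get
\begin{equation*}
\frac{\sigma_k(B(x,r/2))}{r^{n-1}} \leq C\fint_{B(x,r)}\min\{r^{\frac{1}{p}-1}|v_k - c_r|, 1\}^p + C\frac{|B(x,r)\setminus P_k^j|}{r^n} + Cr.
\end{equation*}
Letting $k \to \infty$ and then $r \to 0$, we find $\sigma_\infty(B(x,r)) = o(r^{n-1})$. By (\ref{eq_beta_mass}), $\beta_\infty(x,r) \to 0$.

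We prove (\ref{eq_claim}) on $S$. Up to a null set, $S$ is covered by countably many $C^1$ hypersurfaces $\Gamma$. For $\HH^{n-1}$-a.e.\ $x \in \Gamma \cap B_1$, we have $\sigma_\infty(B(x,r) \setminus \Gamma) = o(r^{n-1})$. The points of $\Gamma \cap B(x,r)$ lie at distance $o(r)$ from the tangent plane at $x$, and $\sigma_\infty(B(x,r)) \leq Cr^{n-1}$. Thus $\beta_\infty(x,r) \to 0$, and the claim is proved.

The limit in (\ref{eq_claim}) also holds $\sigma_\infty$-a.e., so we can fix $0 < s \leq \frac{1}{8}$ such that
\begin{equation}\label{eq_limit_small}
\sigma_\infty\big(\{y \in \overline{B}_{3/4} \mid \beta_\infty(y,2s) \geq 2^{-n}\varepsilon\}\big) < \varepsilon^2.
\end{equation}
Let $N_k := \{y \in B_{3/4} \mid \beta_k(y,s) > \varepsilon\}$, and let $N$ be the compact set of all limits of subsequences of points $y_k \in N_k$. If $y_k \to y$ is such a subsequence, then for every hyperplane $V$,
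\begin{equation*}
\int_{B(y,2s)}\dist(\cdot,V)\dm\sigma_\infty \geq \limsup_k \int_{B(y_k,s)}\dist(\cdot,V)\dm\sigma_k \geq \varepsilon s^n.
\end{equation*}
So $N$ is contained in the set of (\ref{eq_limit_small}). Every compact neighborhood of $N$ contains $N_k$ for large $k$, hence $\limsup_k \sigma_k(N_k) \leq \sigma_\infty(N) < \varepsilon^2$. This contradicts the choice of $u_k$.
\end{proof}

\section{Higher integrability of the gradient}

\begin{thm}\label{thm_integrability}
There exist $0 < \alpha < 1$ and $C \geq 1$, depending only on $n$, $m$, $p$, $Q$, such that for all quasiminimizers $u$ and all admissible balls $B(x,r)$,
\begin{equation}
\int_{B(x,r/2)}|\nabla u|^{p(1+\alpha)} \dm\LL^n \leq Cr^{n-1-\alpha}.
\end{equation}
In particular, this holds for every local minimizer of (\ref{eq_F}) under the assumption (\ref{eq_growth}).
\end{thm}

Gehring's lemma cannot be applied directly, since Theorem~\ref{thm_reverse} says nothing about non-flat balls. As in \cite{LM}, we isolate the iteration in a statement which does not mention minimality (Lemma~\ref{lem_technical}).

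\begin{proof}[Proof of Theorem~\ref{thm_integrability}]
We apply Lemma~\ref{lem_technical} below with $\eta = \eta_0$. Its three assumptions are Proposition~\ref{prop_upper}, Proposition~\ref{prop_porosity} and Theorem~\ref{thm_reverse}. We conclude with $|\nabla u| \leq w$ and $\mu(B(x,r)) \leq Cr^{n-1}$.
\end{proof}

\begin{lem}\label{lem_technical}
Let $w \geq 0$ be a Borel function on $X$, let $\mu := w^p\LL^n$, and let $\sigma \geq \mu$ be a Radon measure with flatness $\beta$ given by (\ref{eq_beta}). We assume that there exist $C_0 \geq 1$, $0 < \eta \leq 1$ and a positive function $s_0(\cdot)$ such that every admissible ball $B = B(x,r)$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item We have $\sigma(B) \leq C_0r^{n-1}$.
\item For all $\varepsilon > 0$, (\ref{eq_porosity}) holds for some $s \in [s_0(\varepsilon),\frac{1}{8}]$.
\item If $\beta(x,r) \leq \eta$, then
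\begin{equation}\label{eq_RH}
\fint_{\frac{1}{4}B}w^p \leq C_0\Big(\fint_B w\Big)^p.
\end{equation}
\end{enumerate}
Then there exist $0 < \alpha < 1$ and $C \geq 1$ (depending on $n$, $p$, $C_0$, $\eta$, $s_0$) such that for all admissible balls $B$ of radius $r$,
\begin{equation}\label{eq_conclusion}
\int_{\frac{1}{2}B}w^{p(1+\alpha)} \leq C\,G(B), \quad \text{where} \quad G(B) := r^{-\alpha}\big(r^{n-1}\mu(B)\big)^{1/2}.
\end{equation}
Moreover, the set of points $x$ such that $\beta(x,r) > \eta$ for all small $r$ is $\HH^{n-1-\alpha}$-null.
\end{lem}

The proof uses a version of Gehring's lemma in which some small balls are exempt from (\ref{eq_RH}). It covers these balls and controls the energy of the covering.

\begin{lem}[Covering Lemma]\label{lem_covering}
Let $B$ be a ball of radius $R$, let $w \in L^p(B)$ be non-negative and let $\mu := w^p\LL^n$. Let $\BB$ be a family of balls contained in $B$, of radius at most $R/100$. We assume that (\ref{eq_RH}) holds for every ball contained in $B$ which is not in $\BB$. Then there is a countable family of disjoint balls $D_i \in \BB$, of radii $r_i$, such that $20D_i \subset B$ and
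\begin{equation}\label{eq_covering}
\int_{\frac{1}{2}B \setminus \bigcup_i 10D_i}w^{p(1+\kappa)} + \sum_i r_i^{-n\kappa}\mu(20D_i)^{1+\kappa} \leq CR^{-n\kappa}\mu(B)^{1+\kappa},
\end{equation}
where $\kappa > 0$ and $C \geq 1$ depend only on $n$, $p$, $C_0$.
\end{lem}

\begin{proof}
We assume that $B = B_1$ and $\mu(B_1) > 0$, and we extend $w$ by $0$. For $x \in \R^n$, we define
\begin{align*}
\rho(x) &:= \max\Big\{\dist(x,B_{2/3}),\ \sup_{B(y,r) \in \BB}(r - |x-y|)\Big\},\\
\phi(x) &:= \sup_{r > \rho(x)}\fint_{B(x,r)}w^p.
\end{align*}
The function $\rho$ is non-negative and $1$-Lipschitz, and $B(x,r) \notin \BB$ when $r > \rho(x)$. The function $\phi$ is lower semicontinuous.

We show first that the level sets of $\phi$ have holes. Let $\Lambda \geq \Lambda_0 := \mu(B_1)/|B_{1/20}|$ and let $x$ satisfy $\phi(x) > \Lambda$. Let $D = B(x,r)$ be the largest ball centered at $x$ on which the average of $w^p$ is at least $\Lambda$. Then $\rho(x) < r \leq \frac{1}{20}$, and
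\begin{equation}\label{eq_CZ}
\mu(D) = \Lambda|D|, \qquad \mu(tD) \leq \Lambda|tD| \quad \text{for all } t \geq 1.
\end{equation}
As $|x| < \frac{2}{3} + r$, the ball $4D$ is contained in $B_1$. It is not in $\BB$, so (\ref{eq_RH}) gives $\fint_{4D}w \geq (\Lambda/C_0)^{1/p}$. Together with (\ref{eq_CZ}) and H\"older's inequality, this yields a constant $c > 0$ such that
\begin{equation*}
|4D \cap \{w^p \geq c\Lambda\}| \geq 2c|D|.
\end{equation*}
Let $y \in 4D$. We have $\rho(y) < 5r$ and $D \subset B(y,5r)$, so $\phi(y) \geq 5^{-n}\Lambda$. If $s \geq r$, then $B(y,s) \subset B(x,5s)$ and the average of $w^p$ on $B(y,s)$ is at most $5^n\Lambda$. If $s < r$, then $B(y,s) \subset 5D$. For $M > 5^n$, the weak type maximal inequality therefore gives
\begin{equation*}
|4D \cap \{\phi > M\Lambda\}| \leq \frac{C\mu(5D)}{M\Lambda} \leq \frac{C}{M}|D|.
\end{equation*}
We fix $M$ so that this is at most $c|D|$. It follows that
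\begin{equation*}
\mu\big(4D \cap \{\Lambda/M < \phi \leq M\Lambda\}\big) \geq c^2\Lambda|D|.
\end{equation*}
By Vitali's lemma, we can select balls $D$ such that the $4D$ are disjoint and the $20D$ cover $\{\phi > \Lambda\}$. Using (\ref{eq_CZ}) again, we obtain
\begin{equation}\label{eq_holes}
\mu(\{\phi > \Lambda\}) + \Lambda|\{\phi > \Lambda\}| \leq C_1\,\mu(\{\Lambda/M < \phi \leq M\Lambda\}).
\end{equation}

For integers $h \geq 0$, let $\mu_h := \mu(\{\phi > M^{2h}\Lambda_0\})$. With $\Lambda = M^{2h+1}\Lambda_0$, (\ref{eq_holes}) implies $\mu_{h+1} \leq C_1(\mu_h - \mu_{h+1})$. Thus $\mu_h \leq q^h\mu(B_1)$, where $q := C_1/(C_1+1)$. By (\ref{eq_holes}) once more, $|\{\phi > M^{2h+1}\Lambda_0\}| \leq Cq^hM^{-2h}$. We choose $\kappa > 0$ such that $qM^{2\kappa} < 1$ and we sum over $h$ to get
\begin{equation}\label{eq_phi}
\int_{B_1}\phi^{1+\kappa} \leq C\mu(B_1)^{1+\kappa}.
\end{equation}

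It remains to choose the balls. We call $B(y,r) \in \BB$ \emph{maximal} if no ball of $\BB$ of radius larger than $2r$ contains $y$. Starting from any ball of $\BB$, we can pass to a ball of $\BB$ which contains its center and is more than twice as large, and repeat until we reach a maximal ball $D$. The radii along this finite chain add up to less than twice the last one, so the initial ball lies in $2D$. We apply Vitali's lemma to the balls $2D$, where $D$ is maximal and $2D$ meets $B_{1/2}$. We obtain disjoint maximal balls $D_i = B(x_i,r_i)$ such that the $10D_i$ cover all the balls of $\BB$ which meet $B_{1/2}$. Since $|x_i| < \frac{1}{2} + 2r_i$ and $r_i \leq \frac{1}{100}$, we have $20D_i \subset B_1$ and $x_i \in B_{2/3}$.

On $B_{1/2} \setminus \bigcup_i 10D_i$, we have $\rho = 0$ and hence $w^p \leq \phi$ a.e. By maximality, $\rho(x_i) \leq 2r_i$. So for $y \in D_i$ we have $\rho(y) \leq 3r_i$ and $20D_i \subset B(y,21r_i)$, whence $r_i^{-n}\mu(20D_i) \leq C\phi(y)$. Now (\ref{eq_covering}) follows from (\ref{eq_phi}).
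\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_technical}]
Let $\kappa$ be given by Lemma~\ref{lem_covering} and let $\theta := \kappa/(1+\kappa)$. We claim that for a suitable $0 < \alpha \leq \theta/4$, every admissible ball $B$ contains a countable family $\mathcal{D}$ of balls such that
\begin{equation}\label{eq_step}
\sum_{D \in \mathcal{D}}G(D) \leq \tfrac{1}{2}G(B), \qquad \int_{\frac{1}{2}B \setminus \bigcup_{\mathcal{D}}\frac{1}{2}D}w^{p(1+\alpha)} \leq C\,G(B).
\end{equation}
The assumptions and (\ref{eq_step}) are invariant when we replace $w$ by $r^{1/p}w(x + r\,\cdot)$ and $\sigma$ by $r^{1-n}\sigma(x + r\,\cdot)$. So we take $B = B_1$.

Let $0 < \lambda \leq \frac{1}{100}$ be a parameter and let $\varepsilon := 2^{-n}\lambda^n\eta$. Until $\lambda$ and $\alpha$ are chosen, the letter $C$ denotes constants which depend only on $n$, $p$, $C_0$, $\eta$. Let $s$ be given by (ii) and set $\tau := s/2$. We take a maximal $\frac{\tau}{2}$-separated set $(y_j)$ in $B_{1/2}$ and we set $B^j := B(y_j,\tau)$. These balls lie in $B_{3/4}$ and have bounded overlap, and their halves cover $B_{1/2}$. We write $j \in J_1$ if $\beta(y_j,\tau) > \lambda^n\eta$, and $j \in J_2$ otherwise.

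Let $j \in J_1$. By (\ref{eq_beta_sub}), $\beta(y,s) > \varepsilon$ for all $y \in B^j$, and by (\ref{eq_beta_mass}), $\sigma(B^j) \geq \varepsilon\tau^{n-1}$. Hence (ii) gives
\begin{equation}\label{eq_J1_count}
\sum_{j \in J_1}\tau^{n-1} \leq C\varepsilon.
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq_J1}
\sum_{j \in J_1}G(B^j) \leq C\tau^{-\alpha}\varepsilon^{1/2}\mu(B_1)^{1/2}.
\end{equation}

Let $j \in J_2$, and let $\BB$ be the family of balls $B(y,r) \subset B^j$ such that $\beta(y,r) > \eta$. By (\ref{eq_beta_sub}), their radii are less than $\lambda\tau$. Lemma~\ref{lem_covering}, applied in $B^j$, gives disjoint balls $D_{ji} \in \BB$ of radii $r_{ji}$. By (\ref{eq_beta_mass}) and (i),
\begin{equation}\label{eq_content}
\sum_i r_{ji}^{n-1} \leq \eta^{-1}\sigma(B^j) \leq C\tau^{n-1}.
\end{equation}
We use $2\alpha \leq \theta/2$, then H\"older's inequality, and finally (\ref{eq_covering}), (\ref{eq_content}) and $r_{ji} \leq \lambda\tau$:
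\begin{align*}
\sum_i\Big(\frac{\tau}{r_{ji}}\Big)^{2\alpha}\mu(20D_{ji})
&\leq \Big(\sum_i r_{ji}^{-n\kappa}\mu(20D_{ji})^{1+\kappa}\Big)^{1-\theta}\Big(\sum_i \tau^{\frac{1}{2}}r_{ji}^{n-\frac{1}{2}}\Big)^{\theta}\\
&\leq C\tau^{-n\theta}\mu(B^j)\,(\lambda^{1/2}\tau^n)^\theta\\
&= C\lambda^{\theta/2}\mu(B^j).
\end{align*}
The first inequality in (\ref{eq_content}) also shows that $\sum_{j,i}r_{ji}^{n-1} \leq C\sigma(B_1) \leq C$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq_J2}
\sum_{j \in J_2}\sum_i G(20D_{ji}) \leq C\tau^{-\alpha}\lambda^{\theta/4}\mu(B_1)^{1/2}.
\end{equation}

The family $\mathcal{D}$ consists of the balls $B^j$ for $j \in J_1$ and the balls $20D_{ji}$ for $j \in J_2$. We fix $\lambda$ so small that $C(\varepsilon^{1/2} + \lambda^{\theta/4}) \leq \frac{1}{4}$, where $C$ is the largest constant in (\ref{eq_J1_count}), (\ref{eq_J1}), (\ref{eq_J2}). This determines the lower bound $s_0(\varepsilon)/2$ for $\tau$. We then fix $\alpha \leq \theta/4$ so small that $(s_0(\varepsilon)/2)^{-\alpha} \leq 2$. The first inequality of (\ref{eq_step}) follows. For the second one, let $j \in J_2$. As $\alpha \leq \kappa$, H\"older's inequality and (\ref{eq_covering}) give
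\begin{equation*}
\int_{\frac{1}{2}B^j \setminus \bigcup_i 10D_{ji}}w^{p(1+\alpha)} \leq C\tau^{-n\alpha}\mu(B^j)^{1+\alpha} \leq C\mu(B^j).
\end{equation*}
The sum over $j$ is at most $C\mu(B_1) \leq C\mu(B_1)^{1/2}$. This proves the claim.

For $N \geq 1$, let $\Phi_N$ be the least constant such that
\begin{equation*}
\int_{\frac{1}{2}B}\min\{w,N\}^{p\alpha}\dm\mu \leq \Phi_N\,G(B)
\end{equation*}
for all admissible balls. It is finite because $\mu(B) \leq C_0^{1/2}G(B)$ by (i). By (\ref{eq_step}), $\Phi_N \leq C + \frac{1}{2}\Phi_N$. Thus $\Phi_N \leq 2C$, and (\ref{eq_conclusion}) follows as $N \to \infty$.

Finally, let $E_k$ be the set of points $x$ such that $B(x,1/k) \subset X$ and $\beta(x,r) > \eta$ for all $r \leq 1/k$. We perform the above construction in an admissible ball $B$ of radius $r \leq 1/k$. For $j \in J_2$, the ball $\frac{1}{2}B^j$ does not meet $E_k$, by (\ref{eq_beta_sub}). So $E_k \cap \frac{1}{2}B$ is covered by the balls $\frac{1}{2}B^j$ with $j \in J_1$. By (\ref{eq_J1_count}) and the choice of $\lambda$ and $\alpha$, the radii $\tau r$ of the balls $B^j$ satisfy $\sum_{J_1}(\tau r)^{n-1-\alpha} \leq \frac{1}{2}r^{n-1-\alpha}$. Repeating this inside each of them, we obtain $\HH^{n-1-\alpha}(E_k \cap \frac{1}{2}B) = 0$.
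\end{proof}

Since no regularity of the coefficients is needed, boundary estimates follow by reflection.

\begin{cor}\label{cor_boundary}
Let $X$ be a bounded Lipschitz domain and assume (\ref{eq_growth}). If $u$ minimizes (\ref{eq_F}) among all functions of $\GSBV^p(X)$, then $\nabla u \in L^q(X)$ for some $q > p$ depending only on $n$, $m$, $p$, $L$, $X$.
\end{cor}

\begin{proof}
Let $v \in \GSBV^p(X)$. The bulk densities of $u$ and $v$ agree a.e.\ on $\{u = v\}$, so (\ref{eq_quasi}) holds with the set $\{u \ne v\}$ in place of $B$. This form of the inequality is preserved by bi-Lipschitz changes of variables, up to a change of $Q$. Near a boundary point, we may thus assume that $X$ is the half-ball $B_\rho \cap \{x_n > 0\}$.

Let $\tilde{u}(x',x_n) := u(x',|x_n|)$. By symmetry, $J_{\tilde{u}} \cap \{x_n = 0\}$ is $\HH^{n-1}$-null. Let $v$ coincide with $\tilde{u}$ outside a ball $B \subset\subset B_\rho$. Its restriction to the upper half-ball, and the reflection of its restriction to the lower one, give two competitors for $u$. We add the two inequalities, and then we add $\int_{B \cap \{v = \tilde{u}\}}|\nabla\tilde{u}|^p$ to both sides. This gives (\ref{eq_quasi}) for $\tilde{u}$, since the jumps of $v$ on $\{x_n = 0\}$ only increase its right-hand side. Theorem~\ref{thm_integrability} applies to $\tilde{u}$, and we conclude by a finite covering of $\overline{X}$.
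\end{proof}

\begin{rmk}
The corollary applies to the Mumford--Shah functional with a fidelity term $\int|u-h|^2$, where $h \in L^\infty(X)$. Indeed, by truncation, its minimizers also minimize (\ref{eq_F}) with $g = 1$ and $f = |\xi|^2 + \min\{|z - h(x)|^2, 4\|h\|_\infty^2\}$.
\end{rmk}

\section{Dimension of the singular part}

With measurable coefficients, regular points cannot be defined by smoothness. We use instead the two conditions that enter $\varepsilon$-regularity theorems: small bulk energy and flatness.

\begin{thm}\label{thm_dimension}
Let $u$ be a quasiminimizer and let $0 < \eta \leq \eta_0$. We define
\begin{equation}
\Sigma := \Big\{x \in X \ \Big|\ \limsup_{r \to 0}\omega(x,r) > 0 \ \text{ or } \ \liminf_{r \to 0}\beta(x,r) > \eta\Big\}.
\end{equation}
There exists $\alpha > 0$, depending only on $n$, $m$, $p$, $Q$, $\eta$, such that $\HH^{n-1-\alpha}(\Sigma) = 0$.
\end{thm}

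\begin{proof}
We apply Lemma~\ref{lem_technical} with this value of $\eta$. Its last assertion handles the condition on $\beta$. For the other one, we argue as in \cite{AFH} and \cite[Section 5]{LM}. By H\"older's inequality,
\begin{equation*}
\omega(x,r)^{1+\alpha} \leq Cr^{-(n-1-\alpha)}\int_{B(x,r)}w^{p(1+\alpha)}.
\end{equation*}
The integrand is locally integrable, so the right-hand side tends to $0$ for $\HH^{n-1-\alpha}$-a.e.\ $x$.
\end{proof}

\begin{appendices}

\section{Generalities about \texorpdfstring{$\BV$}{BV} functions}\label{app_bv}

Our reference is \cite{AFP}. For a measurable $u \colon X \to \R^m$, let $u^{(N)}$ be obtained by truncating each component at the levels $\pm N$. Assume that $u^{(N)} \in \SBV_{\loc}(X;\R^m)$ for all integers $N$. We set $\nabla u := \nabla u^{(N)}$ on $\{|u| < N\}$ and $J_u := \bigcup_N J_{u^{(N)}}$. This set is countably $\HH^{n-1}$-rectifiable and $\nu_u$ denotes its approximate normal. We write $u \in \GSBV^p(X)$ if $\int_X|\nabla u|^p + \HH^{n-1}(J_u)$ is finite, and $u \in \GSBV^p_{\loc}(X)$ if it is finite on compact subsets. Every $\SBV$ function with finite energy is of this type.

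If $\Phi$ is a Lipschitz map which is constant outside a compact subset of $\R^m$, then $\Phi(u) = \Phi(u^{(N)})$ for large $N$. Hence $\Phi(u) \in \SBV_{\loc}(X)$, $|\nabla\Phi(u)| \leq \mathrm{Lip}(\Phi)|\nabla u|$ and $J_{\Phi(u)} \subset J_u$.

We denote by $\partial^* E$ the reduced boundary of a set $E$ of finite perimeter. At $\HH^{n-1}$-a.e.\ point outside $\partial^* E$, the density of $E$ is $0$ or $1$. At each point of $\partial^* E$, the blow-ups of $E$ converge to a half-space. For two such sets, the half-spaces are equal or opposite at $\HH^{n-1}$-a.e.\ common point of the reduced boundaries. If $\varphi \in \SBV(U)$ is scalar and $J \supset J_\varphi$ is a Borel set with $|J| = 0$, the coarea formula \cite[Theorem 3.40]{AFP} gives, for $l_1 < l_2$,
\begin{equation}\label{eq_coarea}
\int_{l_1}^{l_2}\HH^{n-1}\big(U \cap \partial^*\{\varphi > l\} \setminus J\big)\dm l = \int_{U \cap \{l_1 < \varphi < l_2\}}|\nabla\varphi|.
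\end{equation}

A \emph{Caccioppoli partition} of $B_1$ is a countable partition $(P^j)$ whose perimeters in $B_1$ have a finite sum. We use the following results.
\begin{enumerate}[label=(\alph*)]
\item For a Caccioppoli partition, $\HH^{n-1}$-a.e.\ point of $B_1$ is a point of density $1$ of some $P^j$ or belongs to some $\partial^* P^j$ (\cite[Theorem 4.17]{AFP}).
\item A sequence of Caccioppoli partitions of $B_1$, ordered by decreasing measure and with bounded total perimeter, has a subsequence which converges in measure, set by set, to a Caccioppoli partition (\cite[Theorem 4.19]{AFP}).
\item If $v_k \in \SBV(B_1)$ and $\|v_k\|_\infty + \|\nabla v_k\|_p + \HH^{n-1}(J_{v_k})$ is bounded, then a subsequence converges in $L^1$ to some $v \in \SBV(B_1)$ with $\nabla v \in L^p$ and $\HH^{n-1}(J_v) < \infty$ (\cite[Theorems 4.7 and 4.8]{AFP}).
\item Let $\lambda$ be a Radon measure and $0 < s < n$. If $E$ is a Borel set with $\lambda(E) = 0$, then $\lambda(B(x,r)) = o(r^s)$ for $\HH^s$-a.e.\ $x \in E$. If $\lambda$ is absolutely continuous with respect to $\LL^n$, this holds for $\HH^s$-a.e.\ $x$. Both facts follow from \cite[Theorem 2.56]{AFP}; see also \cite[Lemma 5.3]{LM}.
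\end{enumerate}

The next lemma is a weak form of the Poincar\'e inequality of De Giorgi--Carriero--Leaci (\cite{DCL}).

\begin{lem}\label{lem_median}
Let $U \subset B_1$ be a convex open set and let $u \in \GSBV^p(U)$. There exists $c \in \R^m$ such that for all $t > 0$,
\begin{equation}
|U \cap \{|u - c| > t\}| \leq C\Big(\frac{1}{t}\int_U|\nabla u| + \HH^{n-1}(J_u \cap U)\Big),
\end{equation}
where $C$ depends only on $n$, $m$.
\end{lem}

\begin{proof}
Integration along segments gives $\int_U\int_U|\varphi(x) - \varphi(y)| \leq 2^{n+1}|U|\,|D\varphi|(U)$ for smooth $\varphi$, and then for $\varphi \in \BV(U)$ by approximation. If $\varphi \geq 0$ vanishes on at least half of $U$, we deduce that $\int_U\varphi \leq 2^{n+2}|D\varphi|(U)$. Let $c^i$ be a median of the component $u^i$ in $U$. We apply this inequality to the $2m$ functions $\min\{\sqrt{m}\,t^{-1}(u^i - c^i)_\pm, 1\}$. One of them equals $1$ at each point where $|u - c| > t$.
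\end{proof}

\section{Quasiminimizers close to two values}\label{app_two}

\subsection{Statement}

This appendix proves Proposition~\ref{prop_two}. We fix $u$, $b$, $c_1$, $c_2$ and $d$ as in its statement, and constants may now depend on $b$. Note that $0 \leq d \leq b \leq 1$, $|\nabla d| \leq |\nabla u|$ and $J_d \subset J_u$. For $\frac{1}{2} \leq r < R \leq 1$, we set
\begin{equation}
e(r,R) := \frac{1}{(R-r)^p}\int_{B_R}(d^p + a), \qquad r' := \frac{r+R}{2}.
\end{equation}
We also write $n' := n/(n-1)$. All our estimates come from the following lemma.

\begin{lem}\label{lem_trace}
Let $\frac{1}{2} \leq r < R \leq 1$. We have
\begin{equation}\label{eq_cacc}
\mu(B_r) \leq Ce(r,R),
\end{equation}
and if $c_1 = c_2$, then also $\sigma(B_r) \leq Ce(r,R)$. Moreover, for all sets of finite perimeter $E \subset\subset B_r$,
\begin{equation}\label{eq_trace}
\HH^{n-1}(\partial^* E) \leq C\HH^{n-1}(\partial^* E \setminus J_u) + Ce(r,R).
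\end{equation}
\end{lem}

Inequality (\ref{eq_trace}) says that, up to the error $e$, the crack cannot make up nearly all the boundary of a set. It is proved by giving $E$ to one phase or to the other. For pure surface energies, such comparisons appear in the work of David--Semmes (\cite{DS}) and in the elimination lemmas of Tamanini--Congedo and Leonardi (\cite{TC}, \cite{Leonardi}).

We use two standard iteration lemmas (\cite[Lemmas 6.1 and 7.1]{Giusti}).
\begin{enumerate}[label=(I\arabic*)]
\item Let $0 \leq q < 1$ and $k > 0$. If $\psi \geq 0$ is bounded on $[r_0,R_0]$ and $\psi(r) \leq q\psi(R) + K(R-r)^{-k}$ for all $r_0 \leq r < R \leq R_0$, then $\psi(r_0) \leq C(q,k)K(R_0-r_0)^{-k}$.
\item If $Z_j \geq 0$, $Z_{j+1} \leq K2^{kj}Z_j^{n'}$ and $Z_0$ is small enough (depending on $K$, $k$, $n$), then $Z_j \to 0$.
\end{enumerate}

\subsection{Caccioppoli and trace inequalities}

\begin{proof}[Proof of Lemma~\ref{lem_trace}]
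We first separate the two phases by a set $A$. If $c_1 = c_2$, we take $A := \emptyset$. Otherwise, we apply (\ref{eq_coarea}) to $\min\{|u - c_1|, 3b\}$ between the levels $2b$ and $3b$, where $d = b$. We find $l \in (2b,3b)$ such that $A := \{|u - c_1| \leq l\}$ has finite perimeter in $B_1$ and
\begin{equation}\label{eq_A}
\HH^{n-1}(B_R \cap \partial^* A \setminus J_u) \leq \frac{1}{b}\int_{B_R \cap \{d = b\}}|\nabla u| \leq \delta\mu(B_R) + C_\delta\, e(r,R)
\end{equation}
for all $\delta > 0$, by Young's inequality.

We define $\Theta \colon \R^m \to \R^m$ by $\Theta(z) := \min\{1, 2 - |z - c_i|/b\}(z - c_i)$ if $|z - c_i| \leq 2b$ for some $i$, and $\Theta(z) := 0$ otherwise. This map is $2$-Lipschitz, $|\Theta(u)| \leq d$, and
\begin{equation}\label{eq_decomposition}
u = c_1\mathbf{1}_A + c_2(1 - \mathbf{1}_A) + \Theta(u) \quad \text{on } \{d < b\}.
\end{equation}
By Fubini's theorem, there is a radius $s \in (r',R)$ such that $\HH^{n-1}$-a.e.\ point of $\partial B_s \cap \{d < b\}$ is a point of density $1$ of $\{d < b\}$, and
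\begin{equation*}
\HH^{n-1}(\partial B_s \cap \{d = b\}) \leq \frac{4}{R-r}|B_R \cap \{d = b\}| \leq Ce(r,R).
\end{equation*}
Let $0 \leq \zeta \leq 1$ be a Lipschitz function with $\zeta = 0$ in $B_r$, $\zeta = 1$ outside $B_{r'}$ and $|\nabla\zeta| \leq 2/(R-r)$. Let $A'$ be any set of finite perimeter in $B_1$ which coincides with $A$ outside a compact subset of $B_r$. We define
\begin{equation*}
v := \begin{cases}
c_1\mathbf{1}_{A'} + c_2(1 - \mathbf{1}_{A'}) + \zeta\,\Theta(u) & \text{in } B_s,\\
u & \text{in } B_1 \setminus B_s.
\end{cases}
\end{equation*}
In $B_s$, we have $|\nabla v| \leq 2|\nabla u|\mathbf{1}_{B_R \setminus B_r} + 2d/(R-r)$. By (\ref{eq_decomposition}), $v = u$ on $\{d < b\} \setminus B_{r'}$. Therefore
\begin{equation*}
J_v \cap B_r \subset \partial^* A', \qquad J_v \setminus J_u \subset (B_R \cap \partial^* A' \setminus J_u) \cup (\partial B_s \cap \{d = b\}).
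\end{equation*}
The quasiminimality in $B_s$ gives
\begin{multline}\label{eq_comparison}
\mu(B_r) + \HH^{n-1}(B_r \cap J_u \setminus \partial^* A')\\
\leq C_1\big(\mu(B_R \setminus B_r) + \HH^{n-1}(B_R \cap \partial^* A' \setminus J_u) + e(r,R)\big).
\end{multline}

We take $A' = A$ and we use (\ref{eq_A}) with $\delta = 1/(2C_1)$. Adding $C_1\mu(B_r)$ to both sides, we get
\begin{equation*}
\mu(B_r) \leq \frac{C_1 + 1/2}{C_1 + 1}\mu(B_R) + Ce(r,R).
\end{equation*}
This holds for all $\frac{1}{2} \leq r < R \leq 1$, so (I1) yields (\ref{eq_cacc}).

Now we repeat the construction with the radii $(r,r')$ in place of $(r,R)$. By (\ref{eq_cacc}), $\mu(B_{r'}) \leq Ce(r,R)$. Hence (\ref{eq_A}) and (\ref{eq_comparison}) provide a set $A$ such that for all $A'$ as above,
\begin{equation}\label{eq_exchange}
\HH^{n-1}(B_r \cap J_u \setminus \partial^* A') \leq C\HH^{n-1}\big(B_r \cap \partial^* A' \setminus (\partial^* A \cup J_u)\big) + Ce(r,R).
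\end{equation}
If $c_1 = c_2$, the choice $A' = A = \emptyset$ gives the bound on $\sigma(B_r)$.

To prove (\ref{eq_trace}), we use (\ref{eq_exchange}) with the three sets $A' = A$, $A \setminus E$ and $A \cup E$. For each of them, $\partial^* A' \subset \partial^* A \cup \partial^* E$. On the other hand, $\HH^{n-1}$-a.e.\ $x \in \partial^* E$ lies outside $\partial^* A'$ for at least one of them. This is clear if $x \notin \partial^* A$. If $E$ and $A$ blow up at $x$ to the same half-space, then $A \setminus E$ has density $0$ at $x$. If they blow up to opposite half-spaces, then $A \cup E$ has density $1$ at $x$. The sum of the three inequalities thus gives
\begin{equation*}
\HH^{n-1}(\partial^* E \cap J_u) \leq C\HH^{n-1}(\partial^* E \setminus J_u) + Ce(r,R),
\end{equation*}
and (\ref{eq_trace}) follows.
\end{proof}

\subsection{Sobolev and Poincar\'e inequalities}

\begin{lem}\label{lem_sobolev}
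We have
\begin{equation}
\mu(B_{1/2}) \leq C\Big(\int_{B_{3/4}}(d + a^{1/p})\Big)^p.
\end{equation}
\end{lem}

\begin{proof}
Let $\frac{1}{2} \leq r < R \leq \frac{3}{4}$. Let $0 \leq \chi \leq 1$ be a cutoff function with compact support in $B_{r'}$, such that $\chi = 1$ on $B_r$ and $|\nabla\chi| \leq 4/(R-r)$. The function $\varphi := \chi d^p$ takes its values in $[0,1]$. We apply (\ref{eq_trace}), with the radii $(r',R)$, to its level sets. By the coarea formula and (\ref{eq_coarea}),
\begin{equation*}
|D\varphi|(\R^n) = \int_0^1\HH^{n-1}(\partial^*\{\varphi > l\})\dm l \leq C\int|\nabla\varphi| + Ce(r,R).
\end{equation*}
We have $|\nabla\varphi| \leq |\nabla\chi|d^p + C\chi(d^p + |\nabla u|^p)$, so $\int|\nabla\varphi| \leq Ce(r,R)$ by (\ref{eq_cacc}). Setting $F := d^p + a$, the Sobolev inequality in $\BV$ gives
\begin{equation*}
\|F\|_{L^{n'}(B_r)} \leq \frac{C}{(R-r)^p}\|F\|_{L^1(B_R)}.
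\end{equation*}
As $1/p < 1 < n'$, we can interpolate the $L^1$ norm between $L^{1/p}$ and $L^{n'}$. By Young's inequality, there is $k > 0$ depending on $n$, $p$ such that
\begin{equation*}
\|F\|_{L^{n'}(B_r)} \leq \frac{1}{2}\|F\|_{L^{n'}(B_R)} + \frac{C}{(R-r)^k}\Big(\int_{B_{3/4}}F^{1/p}\Big)^p.
\end{equation*}
Then (I1) gives $\int_{B_{5/8}}F \leq C(\int_{B_{3/4}}F^{1/p})^p$. We conclude by (\ref{eq_cacc}) with the radii $(\frac{1}{2},\frac{5}{8})$.
\end{proof}

\begin{lem}\label{lem_poincare}
There exists $\gamma > 0$ such that if $t \geq 0$ and $|B_1 \cap \{d > t\}| \leq \gamma$, then
\begin{equation}
\int_{B_{3/4}}d \leq CT, \quad \text{where} \quad T := t + \int_{B_1}w.
\end{equation}
\end{lem}

\begin{proof}
We may assume $t < b$. We only consider the levels $l \in (t,b)$ for which $E_l := \{d > l\}$ has finite perimeter in $B_1$; almost all levels are of this kind. We set
\begin{gather*}
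h_l := \HH^{n-1}(B_1 \cap \partial^* E_l \setminus J_u), \qquad m_l(r) := |E_l \cap B_r|,\\
Z(r) := \sup_l\,(m_l(r) - h_l)_+.
\end{gather*}
The function $Z$ is non-decreasing and $Z(1) \leq \gamma$. By (\ref{eq_coarea}), $\int_t^b h_l\dm l \leq T$, so
\begin{equation}\label{eq_dZ}
\int_{B_r}d \leq t|B_1| + \int_t^b m_l(r)\dm l \leq C(T + Z(r)).
\end{equation}
It suffices to show that $Z(\frac{3}{4}) \le T$.

Let $\frac{3}{4} \leq r < R \leq 1$. Since $d^p \leq d$ and $a \leq a^{1/p} \leq CT$, (\ref{eq_dZ}) implies
\begin{equation}\label{eq_eZ}
e(r,R) \leq C(R-r)^{-p}(T + Z(R)).
\end{equation}
Consider a level such that $m_l(r) > h_l$. For a.e.\ $s \in (r,r')$, the isoperimetric inequality and (\ref{eq_trace}), applied to $E_l \cap B_s$ with the radii $(r',R)$, give
\begin{equation*}
m_l(s)^{1/n'} \leq C_2\big(h_l + m_l'(s) + e(r,R)\big).
\end{equation*}
We have $h_l < m_l(s) \leq \gamma^{1/n}m_l(s)^{1/n'}$, so the term $h_l$ is absorbed if $C_2\gamma^{1/n} \leq \frac{1}{2}$. Averaging over $s$, we obtain
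\begin{equation*}
m_l(r)^{1/n'} \leq C\,\frac{m_l(R) - m_l(r)}{R-r} + Ce(r,R).
\end{equation*}
Here $m_l(R) - m_l(r) \leq m_l(R) - h_l \leq Z(R)$. Taking the supremum over $l$ and using (\ref{eq_eZ}), we find
\begin{equation*}
Z(r) \leq C(R-r)^{-pn'}(T + Z(R))^{n'}.
\end{equation*}

Suppose that $Z(\frac{3}{4}) > T$. The numbers $Z_j := Z(\frac{3}{4} + 2^{-j-2})$ then satisfy $Z_0 \leq \gamma$ and $Z_{j+1} \leq C2^{pn'j}Z_j^{n'}$. If $\gamma$ is small enough, (I2) gives $Z_j \to 0$. This is impossible because $Z_j \geq Z(\frac{3}{4}) > 0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_two}]
Item (i) is contained in Lemma~\ref{lem_trace}. Item (ii) follows from Lemma~\ref{lem_sobolev} and Lemma~\ref{lem_poincare}, since $a^{1/p} \leq w$.
\end{proof}

\end{appendices}

\begin{thebibliography}{99}

\bibitem{AFH} L. Ambrosio, N. Fusco, J. E. Hutchinson, \emph{Higher integrability of the gradient and dimension of the singular set for minimisers of the Mumford--Shah functional}. Calc. Var. Partial Differential Equations 16 (2003).

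\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.

\bibitem{BDV} A. Braides, A. Defranceschi, E. Vitali, \emph{Homogenization of free discontinuity problems}. Arch. Ration. Mech. Anal. 135 (1996).

\bibitem{BL} D. Bucur, S. Luckhaus, \emph{Monotonicity formula and regularity for general free discontinuity problems}. Arch. Ration. Mech. Anal. 211 (2014).

\bibitem{DFT} G. Dal Maso, G. A. Francfort, R. Toader, \emph{Quasistatic crack growth in nonlinear elasticity}. Arch. Ration. Mech. Anal. 176 (2005).

\bibitem{David} G. David, \emph{Singular sets of minimizers for the Mumford--Shah functional}. Birkh\"auser, 2005.

\bibitem{DS} G. David, S. Semmes, \emph{Quasiminimal surfaces of codimension 1 and John domains}. Pacific J. Math. 183 (1998).

\bibitem{Deangelis} F. Deangelis, \emph{Solution of the Mumford--Shah conjecture}. Preprint, arXiv:2609.26732 (2026).

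\bibitem{DCL} E. De Giorgi, M. Carriero, A. Leaci, \emph{Existence theorem for a minimum problem with free discontinuity set}. Arch. Ration. Mech. Anal. 108 (1989).

\bibitem{DLF} C. De Lellis, M. Focardi, \emph{Higher integrability of the gradient for minimizers of the 2d Mumford--Shah energy}. J. Math. Pures Appl. 100 (2013).

\bibitem{DPF} G. De Philippis, A. Figalli, \emph{Higher integrability for minimizers of the Mumford--Shah functional}. Arch. Ration. Mech. Anal. 213 (2014).

\bibitem{Friedrich} M. Friedrich, \emph{A compactness result in $GSBV^p$ and applications to $\Gamma$-convergence for free discontinuity problems}. Calc. Var. Partial Differential Equations 58 (2019).

\bibitem{Gehring} F. W. Gehring, \emph{The $L^p$-integrability of the partial derivatives of a quasiconformal mapping}. Acta Math. 130 (1973).

\bibitem{GG} M. Giaquinta, E. Giusti, \emph{On the regularity of the minima of variational integrals}. Acta Math. 148 (1982).

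\bibitem{Giusti} E. Giusti, \emph{Direct methods in the calculus of variations}. World Scientific, 2003.

\bibitem{Labourie} C. Labourie, \emph{Uniform rectifiability of brittle fractures in linear elasticity}. Preprint, arXiv:2602.20381 (2026).

\bibitem{LL} C. Labourie, A. Lemenant, \emph{Regularity improvement for the minimizers of the two-dimensional Griffith energy}. Rend. Lincei Mat. Appl. 34 (2023).

\bibitem{LM} C. Labourie, E. Milakis, \emph{Higher integrability of the gradient for the Thermal Insulation problem}. Preprint, arXiv (January 2021).

\bibitem{Leonardi} G. P. Leonardi, \emph{Infiltrations in immiscible fluids systems}. Proc. Roy. Soc. Edinburgh Sect. A 131 (2001).

\bibitem{Meyers} N. G. Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}. Ann. Scuola Norm. Sup. Pisa 17 (1963).

\bibitem{OpenAI} OpenAI, \emph{Interior regularity of planar Mumford--Shah minimizers}. Preprint, github.com/openai/math (2026).

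\bibitem{Rigot} S. Rigot, \emph{Big pieces of $C^{1,\alpha}$-graphs for minimizers of the Mumford--Shah functional}. Ann. Scuola Norm. Sup. Pisa Cl. Sci. 29 (2000).

\bibitem{TC} I. Tamanini, G. Congedo, \emph{Optimal segmentation of unbounded functions}. Rend. Sem. Mat. Univ. Padova 95 (1996).

\end{thebibliography}

\end{document}
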